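\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\YES}{\smallskip\noindent\textnormal{YES Case.} }
\newcommand{\NO}{\smallskip\noindent\textnormal{NO Case.} }

\title{On the Hardness of Finding Tree-Like Cutting Planes Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the complexity of finding short tree-like Cutting Planes refutations. G\"o\"os, Koroth, Mertz and Pitassi proved that proof search in dag-like Cutting Planes is NP-hard. For tree-like proofs they needed a conjecture about Gap-Hitting-Set, and they left open whether such proofs can be found in quasi-polynomial time, as they can for tree-like Resolution. We settle the tree-like case. For some constant $\eps>0$, it is NP-hard to decide whether an unsatisfiable $3$-CNF formula of size $N$ has a tree-like Cutting Planes refutation of size $\poly(N)$, or requires tree-like refutations of length $2^{N^\eps}$ even with arbitrary coefficients and semantic inferences. Hence the system is not automatable in polynomial or quasi-polynomial time unless NP has algorithms of the same kind.

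The reduction also applies to integer programming. Given a polytope in $[0,1]^N$ without integer points, it is NP-hard to tell whether one round of Chv\'atal--Gomory cuts makes it empty or $N^\eps$ rounds are needed. The same gap holds for the depth of branch-and-bound with general disjunctions.

Our proof uses a sketching of sparse vectors similar to one that was used to study the hardness of learning sparse parities. A satisfying assignment gives a sparse codeword, which gives a cut. If there is no satisfying assignment, the sketches of the codewords yield a Fourier-analytic lower bound for all tree-like proofs.
\end{abstract}

\section{Introduction}

Suppose that a system of linear inequalities has no $0/1$ solution, and that this fact has a short proof. Can a short proof be found efficiently? In integer programming, this asks whether a solver can choose its cuts or branchings nearly as well as possible. In proof complexity, it asks whether a proof system is \emph{automatable}. The answer depends on the proofs allowed, and in particular on whether a derived line may be used more than once.

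In this work we show that the task is NP-hard for tree-like Cutting Planes, even when (i) the input is a $3$-CNF formula, (ii) the short proof has small coefficients and a constant number of rounds of cuts, and (iii) the algorithm may output a tree-like proof of length $2^{N^\eps}$ that uses any sound two-premise inference. We begin with the definitions.

\begin{definition}[Cutting Planes \cite{CCT87}]
Let $\Pi$ be a system of integer linear inequalities that includes $0\le x_i\le 1$ for each variable. A \emph{Cutting Planes (CP) refutation} of $\Pi$ derives $0\ge1$ from $\Pi$ by two rules. One may take a nonnegative integer combination of two lines. One may also pass from $\sum_i c\,a_ix_i\ge b$ to $\sum_i a_ix_i\ge\lceil b/c\rceil$, where the $a_i$ and $c>0$ are integers. The refutation is \emph{tree-like} if each line is used as a premise at most once. Its \emph{length} is its number of lines, and its \emph{size} is its number of bits.
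\end{definition}

\begin{definition}[Automatability \cite{BPR00}]
A proof system is \emph{automatable in time $t$} if some algorithm, given an unsatisfiable CNF formula $F$, outputs a refutation of $F$ in time $t(|F|+s)$. Here $s$ is the size of the smallest refutation of $F$ in the system.
\end{definition}

\noindent\emph{Remark}: A clause is read as the inequality saying that its literals sum to at least $1$. In \emph{semantic} CP, lines may have real coefficients, and from two lines one may infer any inequality that they imply over $\{0,1\}$. Our lower bounds hold for semantic CP. Our upper bounds use only the two rules above.

\medskip
Atserias and M\"uller \cite{AM20} proved that automating Resolution is NP-hard, with a gap between polynomial and exponential length. G\"o\"os, Koroth, Mertz and Pitassi \cite{GKMP20} extended this to dag-like CP. The short refutations in both reductions are dag-like. Indeed, tree-like Resolution is automatable in quasi-polynomial time \cite{BP96}, so an exponential gap cannot be NP-hard for it unless NP has quasi-polynomial time algorithms. Alekhnovich and Razborov \cite{AR08}, and later Mertz, Pitassi and Wei \cite{MPW19}, obtained hardness for tree-like Resolution from parameterized problems.

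The closest result to ours is the second theorem of \cite{GKMP20}, which lifts the latter reduction to tree-like CP. It rules out polynomial time automatability under the conjecture that telling hitting sets of size $k$ from those of size $k^2$ needs time $n^{\Omega(k)}$, for some $k$ with $\omega(\log\log n)\le k\le\log^{1/3}n$. The hardness of parameterized covering has recently been much improved \cite{GR26,LZ26}. However, the problem in the conjecture can be solved in quasi-polynomial time, so this route cannot exclude quasi-polynomial proof search. As noted in \cite{GKMP20}, no such search algorithm is known for tree-like CP. We show that none exists unless NP has quasi-polynomial time algorithms.

In integer programming, Caprara and Fischetti \cite{CF96} related the separation of $\{0,\frac12\}$-cuts to the decoding of binary codes, and Eisenbrand \cite{Eis99} showed that separating general Chv\'atal--Gomory cuts is NP-hard. Deciding whether the first Chv\'atal closure is empty is NP-hard as well \cite{CL16,CLL20}. This separates rank one from rank at least two. Recently Del Pia \cite{DP26} showed that integer feasibility for polytopes of rank one is as hard as certain lattice problems. Our work separates rank one from polynomial rank.

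\subsection{Our Results}

\subsubsection*{Hardness of proof search}

\begin{theorem}[Hardness of tree-like CP]\label{thm:main}
There are constants $c,\eps>0$ and a deterministic polynomial time reduction that maps a $3$-CNF formula $\varphi$ to an unsatisfiable $3$-CNF formula $F$, of size $N$, with the following properties.

\YES If $\varphi$ is satisfiable, then $F$ has a tree-like CP refutation of size at most $N^c$ whose coefficients are at most $N^c$ in absolute value.

\NO If $\varphi$ is unsatisfiable, then every tree-like semantic CP refutation of $F$ has length at least $2^{N^\eps}$.
\end{theorem}

\begin{corollary}\label{cor:auto}
If tree-like CP is automatable in polynomial time, then $\mathrm{P}=\mathrm{NP}$. If it is automatable in quasi-polynomial time, then NP has quasi-polynomial time algorithms. If it is automatable in time $2^{s^{o(1)}}$, then $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{n^{o(1)}})$.
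\end{corollary}
\begin{proof}
Run the automating algorithm on $F$ for $t(N+N^c)$ steps. In the YES case it halts. In the NO case, for large $N$, it does not have time to write any refutation.
\end{proof}

\subsubsection*{Hardness of approximating rank and depth}

Chv\'atal rank and branch-and-bound trees are defined in Section~\ref{sec:prelim}. A polytope in $[0,1]^N$ without integer points has rank at most $N$ \cite{BEHS99}, so the next gap is the largest possible up to the value of $\eps$.

\begin{theorem}\label{thm:rank}
For some constant $\eps>0$ the following is NP-hard. Given a polytope $P\subseteq[0,1]^N$ without integer points, described by inequalities with polynomially bounded integer coefficients, decide which of these holds.

\YES The first Chv\'atal closure of $P$ is empty, and $P$ has a branch-and-bound refutation of depth one.

\NO The Chv\'atal rank of $P$ is at least $N^\eps$, and so is the depth of every branch-and-bound refutation.

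\smallskip\noindent
For polytopes given by the clauses of an unsatisfiable $3$-CNF formula, it is NP-hard to distinguish rank at most an absolute constant from rank at least $N^\eps$.
\end{theorem}

We do not claim a lower bound on the length of dag-like refutations of these instances, and we have not optimized $\eps$.

\subsection{Our Techniques}

Our proof has points in common with the work of Bhattacharyya, Gadekar, Ghoshal and Saket \cite{BGGS15} on sparse parities. Building on Austrin and Khot \cite{AK14}, they control the sparse solutions of a \emph{homogeneous} linear system with a sketch. A sparse vector is replaced by its short BCH syndrome, which is nonzero whenever the vector is. A code of large distance then spreads the syndrome, so that unwanted solutions become heavy. They also turn small Fourier coefficients into a bound against all juntas, paying the Fourier $\ell_1$ norm of the junta. We also use a sketch to control a homogeneous system, and our final estimate resembles their bound, with the leaves of a proof search tree in place of juntas.

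The first step is a linear code $\cC$ over a prime field $\F_q$ whose coordinates are divided into blocks. If $\varphi$ is satisfiable, some codeword is very sparse in every block. Otherwise, a codeword whose sketches look sparse on half of the blocks has all its sketches equal to zero. We spread the sketches by Reed--Solomon codes. The way we enforce the clauses, through power sums, Hankel matrices and valuations, is adapted from OpenAI's hardness proof for the closest vector problem \cite{Ope26}, which was later sharpened by Song \cite{Son26}. Hair and Sahai \cite{HS26} have since proved nearly optimal hardness for minimum distance. We need a statement about blocks and sketches, which we prove in full, and we make no new claim about minimum distance itself.

The formula $F$ says that a vector $a$ in a fixed coset of $\cC^\perp$ and a vector $b$ in $\cC^\perp$ differ by a small error confined to a few blocks. A sparse codeword has a small inner product with every such error, but the coset forces that inner product to be close to $q/2$ modulo $q$. Two rounding steps expose the contradiction. A short codeword plays a similar role as a witness in the encryption scheme of Barta, Ishai, Ostrovsky and Wu \cite{BIOW20}.

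For the NO case we give $a$ to Alice and $b$ to Bob, following the communication approach to tree-like CP \cite{IPU94,Kra98}. No error of the required kind lies in the coset. We construct a signed measure on the coset that imitates a random error anyway. Its Fourier coefficients are copied from those of the random error at frequencies close to a codeword, and are zero elsewhere. The sketches make the nearby codeword unique in the sense required. This truncation is in the spirit of Grigoriev's lower bounds for parity \cite{Gri01} and of the Fourier view of lattice problems in \cite{AR05}. The measure has constant total mass, while a factorization norm argument \cite{LS09} shows that each leaf of a shallow search tree has exponentially small mass.

\medskip\noindent
{\bf Organization of the paper.} Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:code} constructs the code. Section~\ref{sec:red} gives the reduction and its completeness, and derives Theorems~\ref{thm:main} and~\ref{thm:rank}. Soundness is proved in Section~\ref{sec:sound}.

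\section{Preliminaries}\label{sec:prelim}

\subsection{Cutting Planes and Threshold Trees}

Let $P\subseteq[0,1]^N$ be a rational polytope. If $c$ is an integer vector and $c\cdot x\ge\delta$ holds on $P$, then $c\cdot x\ge\lceil\delta\rceil$ is a \emph{cut} for $P$. The \emph{Chv\'atal closure} of $P$ is the set of points satisfying all cuts. Finitely many cuts define it \cite{Sch80}. Repeating the operation reaches the integer hull after finitely many rounds \cite{Chv73}, and the number of rounds is the \emph{Chv\'atal rank}.

A \emph{branch-and-bound refutation}, also called a Stabbing Planes proof \cite{BFI18}, is a binary tree. Each inner node branches on $c\cdot x\le\delta$ or $c\cdot x\ge\delta+1$, with $c$ and $\delta$ integral. At each leaf, no point of $P$ satisfies all the inequalities on the path.

Let $\Pi$ be a system of inequalities in $N$ variables, including the bounds $0\le x_i\le1$, with no integer solution. A \emph{threshold tree} for $\Pi$ is a decision tree that queries arbitrary linear inequalities. On every $0/1$ assignment it must output an inequality of $\Pi$ that the assignment violates. Let $d(\Pi)$ be the least depth of such a tree. The following facts are standard \cite{IPU94,CCH89,BFI18}.

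\begin{lemma}\label{lem:trees}
\begin{enumerate}
\item[(i)] If $\Pi$ has a tree-like semantic refutation of length $\ell\ge2$, then $d(\Pi)=O(\log\ell)$.
\item[(ii)] If the polytope of $\Pi$ has Chv\'atal rank $\rho$, then $d(\Pi)=O((\rho+1)\log N)$.
\item[(iii)] If $\Pi$ has a branch-and-bound refutation of depth $\rho$, then $d(\Pi)\le\rho+O(\log N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), maintain a subtree with a violated root, from which some subtrees with satisfied roots have been removed. A violated line that is not an axiom has a violated premise, so some remaining leaf is violated. While at least two leaves remain, query a line that has between one third and two thirds of them in its subtree. If it is violated, make it the root. Otherwise remove its subtree.

For (ii) and (iii), suppose a nonnegative combination of at most $N+1$ inequalities is violated. Binary search on partial sums finds a violated one among them with $O(\log N)$ queries. By Farkas' lemma and Carath\'eodory's theorem, an infeasible system has such a combination equal to $0\ge1$. Likewise, an integer point that violates a cut for a nonempty polytope violates such a combination of the polytope's defining inequalities. For (ii), descend through the closures in this way. For (iii), follow the branching tree and perform one binary search at the leaf. The inequality found belongs to $\Pi$, since the assignment satisfies those on the path.
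\end{proof}

\begin{lemma}[Encoding an equation]\label{lem:encode}
Consider an integer linear equation that has a $0/1$ solution and whose coefficients have total absolute value at most $W$. In time $\poly(W)$ one can construct a $3$-CNF formula, using fresh variables, such that:
\begin{enumerate}
\item[(i)] every $0/1$ solution of the equation extends to a satisfying assignment;
\item[(ii)] both inequalities making up the equation have tree-like CP derivations from the formula, with size and coefficients $\poly(W)$ and with $O(1)$ divisions on any path.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the equation as $\ell_1+\dots+\ell_w=c$, where the $\ell_k$ are literals, repetitions are allowed, and $0\le c\le w\le W$. Let $J$ be least with $2^J>w$. We add the literals to a binary counter using the half-adders
\[
g_{k-1,j}+h_{k,j}=g_{k,j}+2h_{k,j+1}\qquad(1\le k\le w,\ 0\le j<J),
\]
where $h_{k,0}=\ell_k$ and the other variables are fresh. Each half-adder is written as the clauses defining one XOR gate and one AND gate. Unit clauses set $g_{0,j}=h_{k,J}=0$ and set $(g_{w,j})_j$ to the binary digits of $c$. This gives (i).

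Each direction of a half-adder equation holds on the integer hull of a fixed formula in four variables. It therefore has a fixed finite derivation \cite{Chv73}, which we unfold into a tree. Summing these inequalities with weights $2^j$, and cancelling the boundary terms with the unit clauses and the variable bounds, gives (ii).
\end{proof}

\subsection{Coding Theoretic Tools}

Let $q$ be a prime and let $D<q$. The \emph{sketch} of a vector $y:\F_q\to\F_q$ is its syndrome
\[
\sigma_j(y)=\sum_{w\in\F_q}y(w)\,w^j\qquad(0\le j\le D),
\]
where $0^0=1$. A vector is \emph{$T$-sparse} if it has at most $T$ nonzero entries. By the Vandermonde determinant, a $(D+1)$-sparse vector with zero sketch is zero. A vector orthogonal to all vectors with zero sketch is the table of values of a polynomial of degree at most $D$.

\begin{theorem}[Weil; see {\cite[Theorem 5.38]{LN97}}]\label{thm:weil}
If $P\in\F_q[Y]$ is nonconstant and has degree at most $D<q$, then $\big|\sum_{w\in\F_q}\exp(2\pi\mathrm{i}P(w)/q)\big|\le(D-1)\sqrt q$.
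\end{theorem}

\subsection{Some Useful Tools}

For a function $E$ on a finite product $\cX\times\cY$, let $\|E\|$ be the infimum of $\sum_j|c_j|$ over all representations $E(x,y)=\sum_jc_jA_j(x)B_j(y)$ with $|A_j|,|B_j|\le1$. This norm is submultiplicative under pointwise products.

\begin{lemma}\label{lem:gt}
Let $h=\lceil\log_2(|\cX|+|\cY|)\rceil$, and let $\alpha:\cX\to\mathbb{R}$ and $\beta:\cY\to\mathbb{R}$. The indicators of $\alpha(x)<\beta(y)$ and of its negation have norm at most $h+1$.
\end{lemma}
\begin{proof}
Replace the values by their ranks, written with $h$ bits. The first indicator is a sum of $h$ terms. The $j$th term says that the first $j-1$ bits agree and the $j$th bits are $0$ and $1$. The indicator that two strings $s,s'$ agree is $\E[\xi(s)\xi(s')]$, for a uniformly random sign function $\xi$. So each term has norm at most $1$. Taking the complement adds at most $1$.
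\end{proof}

\begin{lemma}\label{lem:decay}
Let $1\le R\le q$ be integers, and let $x$ be a real number at distance at least $1/(2q)$ from $\Z$. Then
\[
\Big|\frac1{R+1}\sum_{e=0}^R\exp(2\pi\mathrm{i}xe)\Big|\le1-\frac{R^2}{8q^2}.
\]
\end{lemma}
\begin{proof}
Let $\delta$ be the distance, and put $\ell=\min\{\lfloor(R+1)/2\rfloor,\lfloor1/(2\delta)\rfloor\}\ge1$. Then $R/(4q)\le\ell\delta\le1/2$. Disjoint intervals of length $2\ell$ cover at least half of $\{0,\dots,R\}$. Inside them, pair $e$ with $e+\ell$. Each pair has a sum of modulus $2\cos(\pi\ell\delta)$, and $\cos(\pi y)\le1-4y^2$ for $0\le y\le1/2$.
\end{proof}

\section{A Code from 3-SAT}\label{sec:code}

Let $\varphi$ have $n$ variables and $m$ clauses, each on three distinct variables. By repeating clauses we may assume that $m\ge n$ and that $m$ is sufficiently large. Set
\begin{equation}\label{eq:params}
T=4096\,m^5,\qquad D=2mT^2,\qquad q\text{ a prime with }16D^2\le q\le32D^2 .
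\end{equation}
A \emph{type} is a pair $\tau=(c,\beta)$, where $c\in[m]$ and $\beta$ is an assignment to the variables of clause $c$ that satisfies it. There are $7m$ types. Two types \emph{conflict} if they give different values to some variable. In particular, distinct types of the same clause conflict.

Let $I$ be the set of triples $(p,\tau,w)$ with $p,w\in\F_q$ and $\tau$ a type. The coordinates with a given $p$ form a \emph{block}, and those with a given $(p,\tau)$ form a \emph{row}. We write $z_{p,\tau}:\F_q\to\F_q$ for a row of $z\in\F_q^I$. Let $\cN$ be the space of vectors all of whose rows have zero sketch.

\begin{theorem}\label{thm:code}
In polynomial time one can compute a basis of a linear code $\cC$, with $\cN\subseteq\cC\subseteq\F_q^I$, that has the following properties.

\YES If $\varphi$ is satisfiable, then $\cC$ contains a $0/1$ vector that has, for each $p$ and $c$, exactly one $1$ among the coordinates $(p,(c,\beta),w)$. For $p=0$ this $1$ has $w=0$.

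\NO Suppose that $\varphi$ is unsatisfiable and $z\in\cC$. If in at least $q/2$ blocks every row of $z$ has the same sketch as some $T$-sparse vector, then $z\in\cN$.
\end{theorem}

The rest of the section proves this theorem.

\medskip\noindent
{\bf Construction of $\cC$.} Given polynomials $\mu_{\tau,j}\in\F_q[X]$ for $0\le j\le D$, let $\lambda_\tau$ be the $\F_q(X)$-linear map on polynomials in $Y$ of degree at most $D$ that sends $Y^j$ to $\mu_{\tau,j}$. A vector $z$ belongs to $\cC$ if there are such polynomials satisfying three conditions.
\begin{enumerate}
\item[(C1)] $\deg\mu_{\tau,j}\le mj$, and $\sigma_j(z_{p,\tau})=\mu_{\tau,j}(p)$ for all $p\in\F_q$.
\item[(C2)] For each $j$, the sum $\sum_\beta\mu_{(c,\beta),j}$ does not depend on $c$.
\item[(C3)] If $\tau=(c,\beta)$, variable $k\in[n]$ occurs in clause $c$, and $\ell\le D$, then $(X-k)^\ell$ divides $\lambda_\tau\big((Y-\beta_k)^\ell\big)$.
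\end{enumerate}
These conditions are linear in $z$ and in the coefficients of the $\mu_{\tau,j}$. So a basis can be found by Gaussian elimination. Taking all $\mu_{\tau,j}=0$ shows that $\cN\subseteq\cC$.

\subsection{YES Case}

Let $\alpha$ satisfy $\varphi$. Choose $Q\in\F_q[X]$ of degree at most $n$ with $Q(0)=0$ and $Q(k)=\alpha_k$ for $k\in[n]$. Set $z(p,\tau,w)=1$ exactly when $\tau$ agrees with $\alpha$ and $w=Q(p)$. Take $\mu_{\tau,j}=Q^j$ if $\tau$ agrees with $\alpha$, and $\mu_{\tau,j}=0$ otherwise. Conditions (C1) and (C2) are immediate. Condition (C3) holds because $X-k$ divides $Q-\alpha_k$.

\subsection{NO Case}

Let $P$ be a set of at least $q/2$ blocks as in the theorem. For $p\in P$, let $y_{p,\tau}$ be a $T$-sparse vector with the same sketch as $z_{p,\tau}$. Let $r_\tau\le T$ be the largest support size of $y_{p,\tau}$ over $p\in P$.

If $r_\tau=0$, every $\mu_{\tau,j}$ vanishes on $P$. It is then zero, since $mD<q/2$. So it suffices to derive a contradiction from the assumption that some $r_\tau$ is positive.

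Fix a type with $r=r_\tau\ge1$, and drop the subscript $\tau$. Let
\[
H=(\mu_{j+j'})_{0\le j,j'<r},\qquad\Delta=\det H .
\]
Then $\deg\Delta\le mr(r-1)<mT^2$. For $p\in P$ we have $H(p)=V^{\sf T}\mathrm{diag}(y_p(w))_wV$, where $V=(w^j)$ has one row for each $w$ in the support of $y_p$. Hence $\Delta(p)\neq0$ exactly when this support has size $r$. In particular $\Delta\ne0$.

Let $g(X,Y)$ be the determinant of the $(r+1)\times(r+1)$ matrix whose first $r$ rows are $(\mu_j,\dots,\mu_{j+r})$ for $0\le j<r$, and whose last row is $(1,Y,\dots,Y^r)$. It has degree $r$ in $Y$, with leading coefficient $\Delta$. Its degree in $X$ is at most $mr^2\le mT^2$.

\begin{lemma}\label{lem:locator}
If $p\in P$ and $y_p(w)\ne0$, then $g(p,w)=0$. Moreover, $\lambda$ vanishes on all multiples of $g$ in $\F_q(X)[Y]$ of degree at most $D$.
\end{lemma}
\begin{proof}
At $X=p\in P$, every vector $(\mu_j,\dots,\mu_{j+r})$ with $j+r\le D$ lies in the span of the vectors $(1,w,\dots,w^r)$ with $y_p(w)\ne0$. This span has dimension at most $r$, which gives the first claim.

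For $j\le D-r$, the polynomial $\lambda(Y^jg)$ is the same determinant with last row $(\mu_j,\dots,\mu_{j+r})$. So it also vanishes on $P$. Its degree is at most $mT^2+mD<q/2$, and hence it is zero.
\end{proof}

For each $k\in[n]$, fix an extension $\val_k$ of the $(X-k)$-adic valuation to an algebraic closure of $\F_q(X)$, with $\val_k(X-k)=1$.

\begin{lemma}\label{lem:val}
Let $\tau=(c,\beta)$, and let variable $k$ occur in clause $c$. Every root $\xi$ of $g$, as a polynomial in $Y$, satisfies $\val_k(\xi-\beta_k)>0$.
\end{lemma}
\begin{proof}
Put $\ell=mT^2$, so that $\ell+2r\le D$. Let $M$ be the matrix of multiplication by $(Y-\beta_k)^\ell$ on $\F_q(X)[Y]/(g)$, in the basis $1,Y,\dots,Y^{r-1}$. By Lemma~\ref{lem:locator},
\[
HM=\Big(\lambda\big(Y^{j+j'}(Y-\beta_k)^\ell\big)\Big)_{0\le j,j'<r}.
\]
Expand $Y^{j+j'}$ in powers of $Y-\beta_k$. Condition (C3) shows that each entry on the right is a polynomial divisible by $(X-k)^\ell$. Multiplying by the adjugate of $H$, we see that $\Delta M/(X-k)^\ell$ has entries in $\F_q[X]$. Its eigenvalues are therefore integral over $\F_q[X]$ and have nonnegative valuation.

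One of these eigenvalues is $\Delta\cdot(\xi-\beta_k)^\ell/(X-k)^\ell$. Thus $\ell\cdot\val_k(\xi-\beta_k)\ge\ell-\val_k(\Delta)\ge\ell-\deg\Delta>0$.
\end{proof}

We now restore the subscripts. No $\xi$ has both $\val_k(\xi)>0$ and $\val_k(\xi-1)>0$. So if $\tau$ and $\tau'$ conflict and $r_\tau,r_{\tau'}\ge1$, then $g_\tau$ and $g_{\tau'}$ have no common root. Their resultant in $Y$ is a nonzero polynomial in $X$ of degree at most $2mT^3$. Since
\[
7m\cdot mT^2+(7m)^2\cdot2mT^3<q/2,
\]
there is $p\in P$ at which none of the $\Delta_\tau$ and none of these resultants vanishes. At this $p$ some $y_{p,\tau}$ is nonzero. By Lemma~\ref{lem:locator}, the vectors $y_{p,\tau}$ of conflicting types have disjoint supports.

The vectors $\sum_\beta y_{p,(c,\beta)}$, for $c\in[m]$, are $7T$-sparse. By (C2) they have the same sketch, so they are all equal, as $14T\le D$. They are nonzero, because the summands for a given clause have disjoint supports. Pick $w$ in their common support. For every clause there is a type $\tau$ of that clause with $y_{p,\tau}(w)\ne0$. No two of these types conflict, so together they satisfy $\varphi$. This contradiction proves Theorem~\ref{thm:code}.\qed

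\section{The Reduction}\label{sec:red}

Both main theorems follow from the next one.

\begin{theorem}\label{thm:red}
Given $\varphi$, one can construct in polynomial time a system $\Pi$ of inequalities with integer coefficients bounded by $\poly(m)$, and a $3$-CNF formula $F$. Neither has a $0/1$ solution, and the following hold.

\YES If $\varphi$ is satisfiable, there is an affine form $Z$ with integer coefficients such that $-1<Z<0$ on the polytope of $\Pi$. Moreover, $F$ has a tree-like CP refutation with size and coefficients $\poly(m)$ and with $O(1)$ divisions on any path.

\NO If $\varphi$ is unsatisfiable, then $d(\Pi)$ and $d(F)$ are $\Omega(m/\log m)$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rank}]
Both instances have size polynomial in $m$. In the YES case, $Z\ge0$ and $Z\le-1$ are cuts for $\Pi$, so its first closure is empty. Branching on these two inequalities is a refutation of depth one. The bound on divisions shows that the polytope of $F$ has rank $O(1)$.

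In the NO case, apply Lemma~\ref{lem:trees} to either instance. Tree-like refutations have length $2^{\Omega(m/\log m)}$, the rank is $\Omega(m/\log^2m)$, and branch-and-bound needs depth $\Omega(m/\log m)$. A small enough $\eps$ gives the stated bounds.
\end{proof}

\subsection{Constraints}

We keep the parameters \eqref{eq:params} and the code $\cC$, and set
\[
R=\lfloor q/(8m^2)\rfloor,\qquad L=2q|I| .
\]
Let $u\in\Z^I$ equal $(q-1)/2$ at the seven coordinates $(0,(1,\beta),0)$, and $0$ elsewhere. Let $G_1,G_2,\dots$ be a basis of $\cC$, written with entries in $\{0,\dots,q-1\}$. Let $u_j\in\{0,\dots,q-1\}$ be the residue of $G_j\cdot u$ modulo $q$.

Every variable ranges over $\{0,1\}$ and belongs to either Alice or Bob. For $i\in I$ and $\ell\in[L]$, Alice has $x^+_{i,\ell}$ and $x^-_{i,\ell}$, and Bob has $y_{i,\ell}$. Alice also has a selector $s_p$ for each block $p$. We abbreviate
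\[
a_i=\sum_\ell x^+_{i,\ell},\qquad a^-_i=\sum_\ell x^-_{i,\ell},\qquad b_i=\sum_\ell y_{i,\ell}.
\]
Each of $r_0$, $r_j$ and $r'_j$ below stands for a sum of $L|I|$ fresh variables. Those in $r'_j$ are Bob's, and the others are Alice's.

\medskip\noindent\emph{Alice's Constraints}:
\begin{align}
G_j\cdot a&=u_j+q\,r_j&&\text{for all }j,\label{eq:A1}\\
a^-_i&=a_i-R\,s_p&&\text{for all }i=(p,\tau,w)\in I,\label{eq:A2}\\
\textstyle\sum_ps_p+r_0&=m+1.\label{eq:A3}
\end{align}

\noindent\emph{Bob's Constraints}:
\begin{equation}\label{eq:B}
G_j\cdot b=q\,r'_j\qquad\text{for all }j.
\end{equation}

\noindent\emph{Cross Constraints}:
\begin{equation}\label{eq:cross}
x^-_{i,\ell}\le y_{i,\ell}\le x^+_{i,\ell}\qquad\text{for all }i\in I,\ \ell\in[L].
\end{equation}

The system $\Pi$ consists of these constraints and the variable bounds. Each equation on its own has a $0/1$ solution. To obtain $F$, replace each equation by the formula of Lemma~\ref{lem:encode}, giving the fresh variables to the owner of the equation. The cross constraints are already clauses of width two.

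Summing \eqref{eq:cross} over $\ell$ and using \eqref{eq:A2} gives
\begin{equation}\label{eq:box}
0\le a_i-b_i\le R\,s_p\qquad\text{for all }i=(p,\tau,w).
\end{equation}

\begin{lemma}
For every $\varphi$, neither $\Pi$ nor $F$ has a $0/1$ solution.
\end{lemma}
\begin{proof}
A solution of $F$ gives a solution of $\Pi$, by Lemma~\ref{lem:encode}(ii). Given a solution of $\Pi$, put $e=a-b$. Its entries lie in $[0,R]$. Modulo $q$, the vector $e-u$ is orthogonal to $\cC$, and hence to $\cN$. So on a row $(0,(1,\beta))$ it is given by a polynomial $P$ of degree at most $D$. Thus $P(w)\in\{0,\dots,R\}$ for $w\ne0$, and $P(0)+(q-1)/2\in\{0,\dots,R\}$, modulo $q$.

As $R\le q/8$, the polynomial $P$ is not constant. The real part of $\sum_w\exp(2\pi\mathrm{i}P(w)/q)$ is at least $(q-1)/2-1>q/4$. But $D\sqrt q\le q/4$, which contradicts Theorem~\ref{thm:weil}.
\end{proof}

\subsection{Completeness}

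Let $z$ be the $0/1$ codeword from the YES case of Theorem~\ref{thm:code}. It has $m$ ones in each block, and $z\cdot u=(q-1)/2$. Write $z\equiv\sum_j\gamma_jG_j\pmod q$ with $0\le\gamma_j<q$. Subtract \eqref{eq:B} from \eqref{eq:A1}, and sum over $j$ with weights $\gamma_j$. The result has the form
\[
z\cdot(a-b)=\frac{q-1}2+qZ,
\]
where $Z$ is an affine form whose coefficients are integers bounded by $\poly(m)$. Summing \eqref{eq:box} over the support of $z$ and using \eqref{eq:A3} gives
\[
0\le z\cdot(a-b)\le m(m+1)R\le q/4 .
\]
Therefore
\begin{equation}\label{eq:Z}
-\frac{q-1}2\ \le\ qZ\ \le\ m(m+1)R-\frac{q-1}2 .
\end{equation}
Both bounds lie strictly between $-q$ and $0$, so $-1<Z<0$ on the polytope of $\Pi$.

Each inequality in \eqref{eq:Z} is a nonnegative integer combination of polynomially many inequalities of $\Pi$, with polynomially bounded multipliers. To refute $F$, derive a separate copy of each inequality used, by Lemma~\ref{lem:encode}. Form the two combinations and divide each by $q$. This gives $Z\ge0$ and $-Z\ge1$, whose sum is $0\ge1$. The refutation is tree-like and has the required size, coefficients and number of divisions.

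\section{Soundness of the Reduction}\label{sec:sound}

Assume from now on that $\varphi$ is unsatisfiable. We prove the NO case of Theorem~\ref{thm:red}.

We work in $\Z_L^I$, identify $\Z_L$ with $\{0,\dots,L-1\}$, and put $\omega=\exp(2\pi\mathrm{i}/L)$. The Fourier transform of $f:\Z_L^I\to\mathbb{C}$ is $\hat f(\theta)=\sum_ef(e)\,\omega^{\theta\cdot e}$. Let
\[
\Lambda=\{b\in\Z_L^I:\ z\cdot b\equiv0\ (\mathrm{mod}\ q)\text{ for all }z\in\cC\},\qquad\cC^*=\tfrac Lq\,\cC,\qquad\cN^*=\tfrac Lq\,\cN .
\]
The annihilator of $\Lambda$ is $\cC^*$. Hence $f$ is supported on $u+\Lambda$ if and only if
\begin{equation}\label{eq:cov}
\hat f(\theta+\eta)=\omega^{\eta\cdot u}\hat f(\theta)\qquad\text{for all }\theta\text{ and all }\eta\in\cC^* .
\end{equation}

Let $S\subseteq\F_q$ be the random set consisting of $0$ and $m$ independent uniform elements. Given $S$, let $\rho_S$ be the following distribution on $\Z_L^I$. The coordinates in the blocks of $S$ are independent and uniform on $\{0,\dots,R\}$, and all other coordinates are zero. Thus $\hat\rho_S(\theta)$ depends only on the blocks of $\theta$ that lie in $S$.

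\subsection{A Signed Measure on the Coset}

Call $x\in\Z_L$ \emph{large} if $x/L$ is at distance at least $1/(2q)$ from $\Z$. Put $t=T/2=2048\,m^5$. Since $R\ge q/(16m^2)$, Lemma~\ref{lem:decay} gives
\begin{equation}\label{eq:small}
|\hat\rho_S(\theta)|\le\Big(1-\frac1{2048\,m^4}\Big)^t\le\exp(-m)\quad\text{if $\theta$ has at least $t$ large entries in the blocks of $S$.}
\end{equation}

\begin{definition}
Let $\theta\in\Z_L^I$. A row of $\theta$ is \emph{thin} if it has at most $t$ large entries. A block is \emph{bad} for $\theta$ if no vector in $\theta+\cN^*$ has all rows of that block thin. The vector $\theta$ is \emph{light} if at most $q/5$ blocks are bad for it. It is \emph{$S$-reduced} if it is light and all its rows in the blocks of $S$ are thin.
\end{definition}

Adding an element of $\cN^*$ does not change which blocks are bad. If $\theta$ is $S$-reduced, then no block of $S$ is bad for it. The next lemma is the only place where we use that $\varphi$ is unsatisfiable.

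\begin{lemma}\label{lem:unique}
Let $\theta$ and $\theta'$ differ in at most one coordinate, and let $\eta\in\cC^*$.
\begin{enumerate}
\item[(a)] If $\theta$ and $\theta'+\eta$ are light, then $\eta\in\cN^*$.
\item[(b)] If $\theta$ and $\theta'+\eta$ are $S$-reduced, then in addition $\eta$ is zero on the blocks of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
A nonzero multiple of $L/q$ cannot be the difference of two elements that are not large.

For (a), discard the blocks that are bad for $\theta$ or for $\theta'+\eta$, and any block in which $\theta$ and $\theta'$ differ. At least $3q/5-1\ge q/2$ blocks remain. For each of them there are $\nu,\nu'\in\cN^*$ such that all rows of $\theta+\nu$ and of $\theta+\eta+\nu'$ in that block are thin. Each row of $\eta+\nu'-\nu$ in the block then has at most $2t=T$ nonzero entries. Write $\eta=(L/q)z$ with $z\in\cC$. We have shown that $z$ satisfies the hypothesis of the NO case of Theorem~\ref{thm:code}, so $z\in\cN$.

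For (b), each row of $z$ in a block of $S$ has at most $2t+1\le D+1$ nonzero entries. Its sketch is zero by (a), so the row is zero.
\end{proof}

Define $f_S:\Z_L^I\to\mathbb{C}$ through its Fourier transform:
\[
\hat f_S(\theta)=
\begin{cases}
\omega^{-\eta\cdot u}\,\hat\rho_S(\theta+\eta)&\text{if $\eta\in\cC^*$ and $\theta+\eta$ is $S$-reduced,}\\
0&\text{if there is no such $\eta$.}
\end{cases}
\]
By Lemma~\ref{lem:unique}(b), two choices of $\eta$ agree on the blocks of $S$. Since $u$ is supported on block $0\in S$, they give the same value. The definition satisfies \eqref{eq:cov}, so $f_S$ is supported on $u+\Lambda$. Also $|\hat f_S|\le1$, and
\begin{equation}\label{eq:mass}
\sum_ef_S(e)=\hat f_S(0)=1 .
\end{equation}

For $i=(p,\tau,w)$, let $V_{S,i}(e)\in\{0,1\}$ indicate that the coordinate $e_i$ is out of range. This means $e_i\notin\{0,\dots,R\}$ if $p\in S$, and $e_i\ne0$ if $p\notin S$. The product $\rho_SV_{S,i}$ is identically zero. We show that $f_SV_{S,i}$ is close to zero in the Fourier sense.

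\begin{lemma}\label{lem:fourier}
Fix $i\in I$ and let $h_S=f_SV_{S,i}$. For every $\theta$ we have $\E_S|\hat h_S(\theta)|^2\le L^2(5/6)^m$.
\end{lemma}
\begin{proof}
Let $p$ be the block of $i$. Expand $V_{S,i}(e)=\sum_{k\in\Z_L}v_{S,k}\,\omega^{ke_i}$, where $|v_{S,k}|\le1$. Let $\theta_k$ be $\theta$ with $k$ added to coordinate $i$. Then
\begin{equation}\label{eq:conv}
\hat h_S(\theta)=\sum_kv_{S,k}\,\hat f_S(\theta_k),
\end{equation}
so $|\hat h_S(\theta)|\le L$. By \eqref{eq:cov}, adding an element of $\cC^*$ to $\theta$ does not change $|\hat h_S(\theta)|$.

If no coset $\theta_k+\cC^*$ contains a light vector, then \eqref{eq:conv} is zero for all $S$. Otherwise, shift $\theta$ so that some $\theta_k$ is light. By Lemma~\ref{lem:unique}(a), for every $k$, all light vectors in $\theta_k+\cC^*$ now lie in $\theta_k+\cN^*$. There are two cases.

\medskip\noindent
{\bf Case (i):} At least $q/5-1$ blocks other than $p$ are bad for $\theta$. These blocks are bad for every vector in every coset $\theta_k+\cN^*$. If $S$ contains one of them, then no such vector is $S$-reduced, and \eqref{eq:conv} is zero. The probability that $S$ avoids them all is at most $(4/5+1/q)^m\le(5/6)^m$, which gives the bound.

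\medskip\noindent
{\bf Case (ii):} Fewer than $q/5-1$ blocks other than $p$ are bad for $\theta$. Then every $\theta_k$ is light. We show that $|\hat h_S(\theta)|\le L\exp(-m)$ for each fixed $S$, which suffices.

If no coset $\theta_k+\cC^*$ contains an $S$-reduced vector, then \eqref{eq:conv} is zero. Otherwise, shift $\theta$ by an element of $\cN^*$ so that some $\theta_{k_0}$ is $S$-reduced. All $\theta_k$ remain light. Suppose that $\theta_k+\eta$ is $S$-reduced for some $\eta\in\cC^*$. By Lemma~\ref{lem:unique}(b), $\eta$ is zero on the blocks of $S$, so $\theta_k$ itself is $S$-reduced. Hence $\hat f_S(\theta_k)$ equals $\hat\rho_S(\theta_k)$ when $\theta_k$ is $S$-reduced, and is zero otherwise.

If all $\theta_k$ are $S$-reduced, then \eqref{eq:conv} is a Fourier coefficient of $\rho_SV_{S,i}$, so it is zero. If not, then $p\in S$, and the row containing $i$ is thin in $\theta_{k_0}$ but not in some other $\theta_k$. That row has $t$ large entries apart from coordinate $i$. By \eqref{eq:small}, every term of \eqref{eq:conv} has modulus at most $\exp(-m)$.
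\end{proof}

\subsection{The Lower Bound for Threshold Trees}

Let $\cX$ be the set of pairs $(S,a)$ such that $S$ has positive probability, $a\in u+\Lambda$, and $a_i\ge R$ for all $i$. Let $\cY=\Lambda$.

A pair $(S,a)\in\cX$ determines an assignment to Alice's variables. Set $s_p=1$ exactly when $p\in S$. Set $x^+_{i,\ell}=1$ exactly when $\ell\le a_i$, and $x^-_{i,\ell}=1$ exactly when $\ell\le a_i-Rs_p$. Her remaining variables can be chosen to satisfy \eqref{eq:A1}--\eqref{eq:A3}, and in the case of $F$ also the clauses encoding them. Fix one such choice. In the same way, $b\in\cY$ determines an assignment satisfying Bob's constraints, with $y_{i,\ell}=1$ exactly when $\ell\le b_i$.

On $\cX\times\cY$, only cross constraints can be violated. A violated cross constraint at $i$ means that $b_i\notin[a_i-Rs_p,\,a_i]$. Since $a_i\ge R$, this interval lies within $\{0,\dots,L-1\}$. So the violation implies $V_{S,i}(a-b)=1$, with the difference taken in $\Z_L^I$.

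Give the inputs the weights
\[
W\big((S,a),b\big)=\frac{\Pr[S]\,f_S(a-b)}{|\Lambda|}.
\]
By \eqref{eq:mass}, the total weight is the fraction of $a\in u+\Lambda$ that have $a_i\ge R$ for all $i$. The group $\Lambda$ contains $q\Z_L^I$. So, given its residue modulo $q$, each $a_i$ is uniform on $L/q$ values, at most one of which is below $R$. Thus
\begin{equation}\label{eq:total}
\sum_{\cX\times\cY}W\ \ge\ 1-\frac{q|I|}L=\frac12 .
\end{equation}

\begin{lemma}\label{lem:disc}
For every $i\in I$ and every function $E$ on $\cX\times\cY$,
\[
\Big|\sum_{(S,a),b}E\big((S,a),b\big)\,W\big((S,a),b\big)\,V_{S,i}(a-b)\Big|\le\|E\|\cdot L\,(5/6)^{m/2}.
\]
\end{lemma}
\begin{proof}
It suffices to treat $E=A_S(a)B(b)$ with $|A_S|,|B|\le1$. Extend $A_S$ and $B$ by zero to $\Z_L^I$. Each is supported on at most $|\Lambda|$ points. With $h_S$ as in Lemma~\ref{lem:fourier}, Fourier inversion shows that the sum equals
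\[
\frac1{|\Lambda|\,L^{|I|}}\sum_\theta\E_S\big[\hat h_S(\theta)\hat A_S(-\theta)\big]\,\hat B(\theta).
\]
Apply the Cauchy--Schwarz inequality over $S$ together with Lemma~\ref{lem:fourier}, and then Cauchy--Schwarz over $\theta$. The modulus is at most
\[
\frac{L\,(5/6)^{m/2}}{|\Lambda|}\Big(\E_S\,L^{-|I|}\sum_\theta|\hat A_S(\theta)|^2\Big)^{1/2}\Big(L^{-|I|}\sum_\theta|\hat B(\theta)|^2\Big)^{1/2}.
\]
By Parseval's identity, each of the last two factors is at most $|\Lambda|^{1/2}$.
\end{proof}

Now consider a threshold tree of depth $d$ for $\Pi$ or for $F$. Every variable belongs to Alice or to Bob. So on $\cX\times\cY$, each query compares a real function of $(S,a)$ with a real function of $b$. Let $h=\lceil\log_2(|\cX|+|\cY|)\rceil$, which is at most $\poly(m)$. By Lemma~\ref{lem:gt}, the indicator $E$ of the inputs reaching a given leaf has $\|E\|\le(h+1)^d$.

A leaf that is reached by some input must name a cross constraint, say at coordinate $i$. Then $V_{S,i}(a-b)=1$ on all inputs that reach it. By Lemma~\ref{lem:disc}, their total weight has modulus at most $(h+1)^dL(5/6)^{m/2}$. The leaves partition $\cX\times\cY$, and there are at most $2^d$ of them. Comparing with \eqref{eq:total}, we obtain
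\[
\frac12\ \le\ (2h+2)^d\,L\,(5/6)^{m/2}.
\]
Since $h$ and $L$ are at most $\poly(m)$, this gives $d=\Omega(m/\log m)$ and completes the proof of Theorem~\ref{thm:red}.\qed

\end{document}
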